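\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,fullpage}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Even Artin groups are poly-free}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every even Artin group is poly-free and has a normally poly-free subgroup of finite index. This answers a question of Bestvina for this class of groups. It follows that even Artin groups are left-orderable and satisfy the Farrell--Jones, Baum--Connes and strong Atiyah conjectures.

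The proof is an induction on the vertices of the defining graph, by means of retractions and amalgamated products. A complete graph provides no amalgamated product. In that case we kill the square of one generator. The quotient is virtually an Artin group whose graph is not complete, and we control the kernel with a pair of two-dimensional CAT(0) complexes.
\end{abstract}

\maketitle

Let $\Gamma$ be a finite simple graph with vertex set $S$, in which each edge $\{s,t\}$ carries an integer label $m_{st}\geq 2$. The Artin group of $\Gamma$ is
$$A:=\langle\, S \mid \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}\ \text{ for every edge } \{s,t\}\,\rangle .$$
It is \emph{even} if all labels are even. Right-angled Artin groups are the case where all labels are~$2$. Even Artin groups share an important feature with graph products: they retract onto the subgroup generated by any set of vertices.

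Hamza \cite[Section 2]{Ham} uses this feature to compute the graded Lie algebras of graph products. His argument is an induction on the vertices. A missing edge splits the group as an amalgamated product, and the retractions ensure that the splitting passes to the Lie algebras. A complete graph gives a direct product, and the induction stops there. For even Artin groups, such an induction reaches the groups of FC type, in which every complete subgraph defines a direct product of Artin groups with one or two generators; see \cite{Wu} and \cite{ELM}. It says nothing about the other complete graphs.

In this paper we carry the induction through all complete graphs, and we apply it to a different problem.

\subsection*{Poly-free groups and the question of Bestvina}
A group $G$ is \emph{poly-free} if it has a finite series
$$G=G_0\trianglerighteq G_1\trianglerighteq\dots\trianglerighteq G_n=1$$
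whose quotients are free groups, of arbitrary rank. It is \emph{normally poly-free} if the $G_i$ can be chosen normal in $G$. Bestvina \cite{Bes} asked whether Artin groups are virtually poly-free.

Right-angled Artin groups are poly-free, by independent work of Duchamp--Krob \cite{DK}, Howie \cite{How} and Hermiller--\v{S}uni\'c \cite{HS}. Blasco-Garc\'ia, Mart\'inez-P\'erez and Paris \cite{BMP} extended this to even Artin groups of FC type. Blasco-Garc\'ia \cite{BG} treated the even Artin groups with no label $2$, and those with three generators. Wu \cite{Wu} reduced the problem for even Artin groups to complete graphs. Jankiewicz and Schreve \cite{JS} proved virtual poly-freeness for certain two-dimensional Artin groups. We settle the even case.

\begin{Theorem}\label{main}
Every even Artin group is poly-free, and has a normally poly-free subgroup of finite index.
\end{Theorem}

We do not answer the question for Artin groups with odd labels.

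\subsection*{Results on complete graphs}
Let $A$ be even. For $T\subset S$, let $A_T$ be the subgroup generated by $T$. For $s\in S$, put $A_{-s}:=A_{S\setminus\{s\}}$, and let $\rho_s\colon A\to A_{-s}$ be the retraction which kills~$s$.

The proofs in \cite{BMP} and \cite{BG} show that $\ker\rho_v$ is free for a suitable vertex $v$. In general there is no such vertex, as the example below shows. We therefore kill $v^2$ instead of $v$. Write $\ncl{v^2}$ for the normal closure of $v^2$ in $A$.

\begin{Theorem}\label{square}
Let $A$ be an even Artin group and $v\in S$. Let $N$ be a normal subgroup of $A$ such that $N\cap A_{\{v,s\}}=1$ for every $s\in S$. Then $N\cap\ncl{v^2}$ is free.
\end{Theorem}

The quotient $A/\ncl{v^2}$ contains an Artin group $D$ with index $2$. If $v$ lies on two edges with labels at least $4$, then the graph of $D$ is not complete, so $D$ is an amalgamated product. This graph may have odd labels, and then the retractions onto the two factors are lost. We replace them by representations by monomial matrices. The outcome is the missing step of the induction.

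\begin{Proposition}\label{step}
Let $A$ be an even Artin group on a complete graph. Let $v,a,b$ be distinct vertices with $m_{va}\geq4$ and $m_{vb}\geq 4$, and put $N:=\ker\rho_a\cap\ker\rho_b$. There exist a subgroup $A^\circ\supset N$ of finite index in $A$, an integer $d$, a homomorphism $\mu\colon A^\circ\to (A_{-v})^d$, and a chain
$$N\cap\ker\mu=N_0\supset N_1\supset\dots\supset N_{d+2}=1$$
of normal subgroups of $A^\circ$ such that every $N_{i-1}/N_i$ is free.
\end{Proposition}

\subsection*{Application to group rings}
Theorem~\ref{main} has the following consequences.

\begin{Corollary}\label{cor}
Let $A$ be an even Artin group.
\begin{enumerate}
\item[(i)] The group $A$ is locally indicable and left-orderable. Its group algebra over any field has no zero divisors and only trivial units.
\item[(ii)] It satisfies the strong Atiyah conjecture over $\mathbb{C}$.
\item[(iii)] It satisfies the Baum--Connes conjecture with coefficients.
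\item[(iv)] It satisfies the $K$- and $L$-theoretic Farrell--Jones conjectures with coefficients in additive categories.
\end{enumerate}
\end{Corollary}

Wu \cite{Wu} obtained (iv) when every complete subgraph has at most three vertices, or has all labels at least $6$, or is a join of such graphs along edges labelled $2$.

\subsection*{Example}
Consider the complete graph on $\{v,a,c,b\}$ with
$$m_{va}=m_{ac}=m_{cb}=m_{bv}=4,\qquad m_{vc}=m_{ab}=2 .$$
Its Artin group is not of FC type, has labels equal to $2$, and is not a direct product of smaller standard subgroups.

None of the four groups $\ker\rho_s$ is free. By symmetry it is enough to consider the kernel $K$ of $A_{\{v,a,b\}}\to A_{\{a,b\}}=\Z^2$. By the presentation \eqref{presK} below, $K$ is generated by four elements. If it were free, the Euler characteristic of $A_{\{v,a,b\}}$ would be $0$. But the presentation complex of this group is aspherical \cite{CD}, so its Euler characteristic is $1-3+3=1$.

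The group $D$ has generators $a,b,a',b',c$. The first four generate the product of free groups $\langle a,b'\rangle\times\langle a',b\rangle$, and each of them is joined to $c$ by an edge labelled $4$. The missing edge $\{a,b'\}$ gives the amalgamated product that we use.

\subsection*{Structure of the paper}
After some prerequisites, Section~\ref{sec:lines} studies groups glued along the lines of a geometry without triangles, and proves a freeness criterion for their subgroups. Section~\ref{sec:square} shows that $\ker\rho_v$ is such a group and deduces Theorem~\ref{square}. Section~\ref{sec:double} describes $D$ and its monomial representations. Section~\ref{sec:main} proves Proposition~\ref{step}, Theorem~\ref{main} and Corollary~\ref{cor}. The following notation is attached to a fixed vertex $v$ of an even Artin group.

\medskip
\begin{center}
\begin{tabular}{@{}ll@{}}
\toprule
Symbol & Meaning\\
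\midrule
$v^\perp$ & The vertices joined to $v$ by an edge labelled $2$.\\
$L$ & The vertices joined to $v$ by an edge with label at least $4$.\\
$k_s$ & The integer $m_{vs}/2$, for $s\in v^\perp\cup L$.\\
$B$, $C$ & The subgroups $A_{-v}$ and $A_{v^\perp}$.\\
$K$ & The kernel of $\rho_v\colon A\to B$.\\
\bottomrule
\end{tabular}
\end{center}

\section*{Prerequisites on Artin groups, trees and CAT(0) complexes}

\subsection*{Groups}
We use the following standard facts.

$\bullet$ Poly-free groups are closed under subgroups and extensions. Groups with a normally poly-free subgroup of finite index are closed under subgroups and finite direct products.

$\bullet$ A normal subgroup of an amalgamated product or of an HNN extension which meets the vertex groups trivially acts freely on the Bass--Serre tree. It is therefore free \cite{Ser}.

$\bullet$ In any Artin group, $A_T$ is the Artin group of the full subgraph on $T$ \cite{Lek}. Hence, if two distinct vertices $s,t$ are not joined by an edge, then
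\begin{equation}\label{split}
A=A_{-s}*_{A_{S\setminus\{s,t\}}}A_{-t}.
\end{equation}

$\bullet$ Two commuting elements satisfy every Artin relation of even length. So, if all edges between $T$ and $S\setminus T$ have even labels, killing $S\setminus T$ defines a retraction $A\to A_T$. In particular, in an even Artin group the exponent sum of each generator is a homomorphism to $\Z$.

\subsection*{CAT(0) complexes}
Our reference is \cite{BH}. We consider simplicial complexes of dimension at most $2$, built from finitely many shapes of Euclidean simplices. The link $\Lk(u)$ of a vertex is a metric graph. The angle between two edges at $u$ is the minimum of $\pi$ and of their distance in $\Lk(u)$.

We need the developability theorem \cite[II.12.28 and III.$\mathcal{C}$.4.17]{BH}. Let a simple complex of groups be given over a poset whose geometric realization is a simply connected complex as above. Assume that no vertex link of a local development contains a cycle of length less than $2\pi$. Then the local groups embed in their direct limit, and the development over this limit is CAT(0).

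Finally, if a graph has no cycle with fewer than $8$ edges, then a path of $4$ edges without backtracking is a shortest path between its ends.

\section{Line systems}\label{sec:lines}

\subsection{The complex of a line system}
Let $(y_x)$ be a family of elements of a group. A \emph{short relation} is an equality $h_1\cdots h_r=1$, where $r\in\{2,3\}$, the indices $x_1,\dots,x_r$ are distinct, and $1\neq h_i\in\langle y_{x_i}\rangle$.

\begin{defi}
Let $q\in\{2,\infty\}$. A \emph{line system} of order $q$ consists of:
\begin{itemize}
\item a simple bipartite graph $I$, whose two kinds of vertices are called points and lines; we write $x\in\ell$ if the point $x$ is adjacent to the line $\ell$;
\item for each line $\ell$, a group $G_\ell$ generated by a family $(y_x)_{x\in\ell}$ of elements of order~$q$.
\end{itemize}
Its \emph{limit} $G$ has one generator $y_x$ for each point $x$. The relations are those of all the groups $G_\ell$, together with $y_x^2=1$ if $q=2$. The system is \emph{admissible} if $I$ has no cycle with fewer than $8$ edges, and no family $(y_x)_{x\in\ell}$ has a short relation in $G_\ell$.
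\end{defi}

We attach a complex $Z$ to the system, in the manner of the triangles of groups of Gersten and Stallings \cite{Sta}. Its vertices of type $0$ are the elements $g\in G$. Its vertices of types $1$ and $2$ are the cosets $g\langle y_x\rangle$ and $gG_\ell$, each tagged with its index $x$ or $\ell$. The simplices are the edges $\{g,g\langle y_x\rangle\}$ and $\{g,gG_\ell\}$, the triangles $\{g,g\langle y_x\rangle,gG_\ell\}$ with $x\in\ell$, and their faces. Edges between types $0$ and $2$ have length $\sqrt2$, and the other edges have length $1$. So each triangle has angles $\pi/4,\pi/2,\pi/4$ at its vertices of types $0,1,2$.

\begin{prop}\label{cat}
Assume that the line system is admissible.
\begin{enumerate}
\item[(i)] Each $G_\ell$ embeds in $G$, each $y_x$ has order $q$ in $G$, and $Z$ is \textup{CAT(0)}.
\item[(ii)] The link of a vertex of type $0$ is $I$. The link of $g\langle y_x\rangle$ is the complete bipartite graph on the elements of this coset and the lines through $x$. The link of $gG_\ell$ is the graph which joins each $h\in gG_\ell$ to the cosets $h\langle y_x\rangle$, for $x\in\ell$. The links of types $0$ and $2$ have no cycle with fewer than $8$ edges.
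\item[(iii)] The family of all the $y_x$ has no short relation in $G$.
\end{enumerate}
\end{prop}

\begin{proof}
The groups $1$, $\langle y_x\rangle$ and $G_\ell$ form a simple complex of groups with direct limit $G$. The underlying complex is the cone on $I$, which is simply connected, and the development is $Z$. The links of the local developments are the graphs in (ii). In a link of type $2$, a cycle with $2r$ edges, $r\in\{2,3\}$, would spell a short relation in $G_\ell$. So cycles in links of types $0$ and $2$ have at least $8$ edges of length $\pi/4$. Cycles in links of type $1$ have at least $4$ edges of length $\pi/2$. The developability theorem gives (i) and (ii).

For $1\neq h\in\langle y_x\rangle$, the path $g,\ g\langle y_x\rangle,\ gh$ makes the angle $\pi$ at its midpoint. It is a local geodesic, hence a geodesic. Two such paths which leave $g$ with different indices $x$ make an angle at least $\pi/2$. A short relation with $r=2$ would give two geodesics from $1$ to $h_1$. One with $r=3$ would give a geodesic triangle on $1,h_1,h_1h_2$ with angle sum at least $3\pi/2$. Both are impossible in a CAT(0) space.
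\end{proof}

\subsection{The groups carried by the lines}
For $k\geq2$, put
$$F_k:=\langle\, y_n\ (n\in\Z)\mid y_ny_{n+1}\cdots y_{n+k-1}=y_{n+1}y_{n+2}\cdots y_{n+k}\ (n\in\Z)\,\rangle .$$
The relations eliminate in turn $y_k,y_{k+1},\dots$ and $y_{-1},y_{-2},\dots$. So $F_k$ is free on $y_0,\dots,y_{k-1}$. With $z:=y_0\cdots y_{k-1}$, we have $y_nz=zy_{n+k}$, and therefore
$$y_{i+jk}=z^{-j}y_iz^{j}\qquad(0\leq i<k,\ j\in\Z).$$
Let $\bar F_k$ be the quotient of $F_k$ by the relations $y_n^2=1$. It is the free product of the $k$ groups $\langle\bar y_0\rangle,\dots,\langle \bar y_{k-1}\rangle$ of order $2$.

\begin{lemm}\label{local}
The elements $y_n^2$, for $n\in\Z$, freely generate a free subgroup of $F_k$. The families $(y_n)$ in $F_k$ and $(\bar y_n)$ in $\bar F_k$ have no short relation.
\end{lemm}

\begin{proof}
Let $Y$ be the tree with vertex set $\bar F_k$ and edges $\{g,g\bar y_i\}$, for $0\leq i<k$. For $n=i+jk$, let $e_n$ be the edge $\{\bar z^{-j},\bar z^{-j}\bar y_i\}$. The vertices $\bar z^{-j}$ are at mutual distance at least $k\geq 2$, so the edges $e_n$ are distinct. The element $\bar y_n$ inverts $e_n$, and an automorphism of a tree inverts at most one edge. So the $\bar y_n$ are distinct. A product of three of them has odd length, and is not trivial. Thus $(\bar y_n)$ has no short relation.

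The kernel of $F_k\to\bar F_k$ is the fundamental group of the graph obtained from $Y$ by doubling every edge. Its abelianization is free on the resulting bigons, and the class of $y_n^2$ is the bigon over $e_n$. Hence any $r$ of the $y_n^2$ generate a free group which maps onto $\Z^r$. They are therefore a basis of it.

In a short relation among the $y_n$, the exponents add up to $0$. So either all are even, or exactly two are odd. The first case contradicts the previous paragraph. The second gives $\bar y_n=\bar y_{n'}$ for some $n\neq n'$, which is also impossible.
\end{proof}

\subsection{A freeness criterion}
Consider a line system of order $\infty$ of the following kind. The points of each line $\ell$ are indexed by $\Z$, and $G_\ell$ is a copy of $F_k$ with its family $(y_n)$, for some $k\geq2$ which depends on $\ell$. We call such a system \emph{standard}. Replacing each $F_k$ by $\bar F_k$ gives a system of order $2$. Its limit $\bar G$ is the quotient of $G$ by the relations $y_x^2=1$.

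\begin{prop}\label{morse}
Consider a standard line system whose graph $I$ has no cycle with fewer than $8$ edges. Let $H$ be a subgroup of $\ker(G\to\bar G)$ which meets all conjugates of the groups $G_\ell$ and $\langle y_x\rangle$ trivially. Then $H$ is free.
\end{prop}

\begin{proof}
By Lemma~\ref{local}, both systems are admissible. Let $Z$ and $\bar Z$ be their CAT(0) complexes. The group $H$ acts freely on $Z$, and the natural map $Z\to\bar Z$, $u\mapsto\bar u$, is $H$-invariant. We construct an $H$-invariant tree in $Z$ by Morse theory, as in \cite{BB}. The height is measured in $\bar Z$.

\emph{Step 1: the height.} Fix a vertex $o$ of $\bar Z$. The height of a vertex $u$ of $Z$ is the pair $(d(o,\bar u),\text{type of }u)$, and heights are ordered lexicographically. The height is $H$-invariant, and adjacent vertices have different heights.

A geodesic between two vertices of $\bar Z$ is cut by the vertices it meets into finitely many pieces. Each piece is an edge or crosses finitely many triangles. Unfolding these triangles by reflections turns the piece into a straight segment of the plane with ends in $\Z^2$. So $d(o,\bar u)$ is a sum of square roots of positive integers. Only finitely many such sums lie below a given bound. Hence the heights can be listed in an increasing sequence.

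\emph{Step 2: descending links are forests.} Let $\Lk^-(u)$ be the full subgraph of $\Lk(u)$ on the neighbours of smaller height. It is empty if $\bar u=o$. Assume that $\bar u\neq o$. If $w$ is a vertex of $\Lk^-(u)$, then $d(o,\bar w)\leq d(o,\bar u)$. So the comparison triangle of $o,\bar u,\bar w$ has an acute angle at $\bar u$, and $\angle_{\bar u}(o,\bar w)<\pi/2$. The triangle inequality for angles gives
\begin{equation}\label{close}
d_{\Lk(\bar u)}(\bar w,\bar w')<\pi\qquad\text{for all vertices } w,w' \text{ of }\Lk^-(u).
\end{equation}

Suppose that $u$ has type $0$. Then $\Lk(u)\to\Lk(\bar u)$ is an isomorphism. A cycle in $\Lk^-(u)$ would contain a path of $4$ edges without backtracking. Its ends would be at distance $\pi$, contrary to \eqref{close}.

Suppose that $u$ has type $1$. Distinct neighbours of type $2$ correspond to distinct lines, so their images are at distance $\pi$ in $\Lk(\bar u)$. Thus $\Lk^-(u)$ has at most one vertex of type~$2$, and it has no cycle.

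Suppose that $u=gG_\ell$, and that $\Lk^-(u)$ contains a cycle
$$h_0,\ w_1,\ h_1,\ \dots,\ w_r,\ h_r=h_0,$$
with indices modulo $r$. Here $w_i=h_{i-1}\langle y_{x_i}\rangle$ and $h_i=h_{i-1}y_{x_i}^{n_i}$, where $n_i\neq0$ and $x_i\neq x_{i+1}$. We get $y_{x_1}^{n_1}\cdots y_{x_r}^{n_r}=1$ in $G_\ell$. By Lemma~\ref{local}, some $n_i$ is odd. Then $\bar h_{i-1}\neq\bar h_i$, so
$$\bar w_{i-1},\ \bar h_{i-1},\ \bar w_i,\ \bar h_i,\ \bar w_{i+1}$$
is a path of $4$ edges without backtracking in $\Lk(\bar u)$. Its ends are at distance $\pi$, contrary to~\eqref{close}.

\emph{Step 3: the tree.} For each vertex $u$ of $Z$, choose one edge from $u$ to each component of $\Lk^-(u)$. As $H$ acts freely on the vertices, this can be done $H$-equivariantly. Let $T$ be the graph formed by all the vertices of $Z$ and the chosen edges.

Let $Z_n$ be the full subcomplex of $Z$ on the vertices with one of the first $n$ heights, and put $T_n:=T\cap Z_n$. We obtain $Z_n$ from $Z_{n-1}$ by attaching a cone on $\Lk^-(u)$ for each new vertex $u$. By Step 2, the union of $\Lk^-(u)$, of $u$, and of the edges chosen at $u$ is a tree. This tree is a deformation retract of the cone. So $Z_n$ deformation retracts onto $Z_{n-1}\cup T_n$, and by induction onto $T_n$. Since $Z=\bigcup Z_n$ is connected and simply connected, so is $T$. Thus $H$ acts freely on a tree.
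\end{proof}

\section{Proof of Theorem~\ref{square}}\label{sec:square}

Let $A$ be an even Artin group and $v\in S$. We first present $K=\ker\rho_v$, as in \cite{BMP} and~\cite{BG}. The kernel of $B*\langle v\rangle\to B$ is free on the elements $v_g:=gvg^{-1}$, for $g\in B$. Moreover
$$(vs)^k=v_1v_s\cdots v_{s^{k-1}}\,s^k\quad\text{and}\quad (sv)^k=v_sv_{s^2}\cdots v_{s^k}\,s^k .$$
So $K$ has the generators $v_g$ and the defining relations
\begin{equation}\label{presK}
v_gv_{gs}\cdots v_{gs^{k_s-1}}=v_{gs}v_{gs^2}\cdots v_{gs^{k_s}}\qquad(g\in B,\ s\in v^\perp\cup L).
\end{equation}
For $s\in v^\perp$ they read $v_g=v_{gs}$. They say that $v_g$ depends only on the coset $gC$.

We now define a line system. For $s\in L$, put $C_s:=A_{v^\perp\cap s^\perp}$. This subgroup of $C$ commutes with $s$. The points are the cosets $gC\in B/C$. The lines of type $s\in L$ are the cosets $g\langle s\rangle C_s$ in $B$. The points of such a line are the $gs^nC$, for $n\in\Z$. They are distinct, as the exponent sum of $s$ shows, and their indexing is well defined up to a shift. We give this line the group $F_{k_s}$, with $y_n$ attached to $gs^nC$.

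This is a standard line system. By \eqref{presK} its limit is $K$, with $y_{gC}=v_g$. We denote its graph by $I(A,v)$.

\begin{prop}\label{girth}
The graph $I(A,v)$ has no cycle with fewer than $8$ edges.
\end{prop}

\begin{proof}
We use induction on $|S|$. If $L$ is empty there are no lines. Suppose that there is a cycle $x_1,\ell_1,\dots,x_r,\ell_r$ with $r\in\{2,3\}$, and take indices modulo $r$. Let $s_i$ be the type of $\ell_i$. Choose $g_i$ in the coset $\ell_i$ with $x_i=g_iC$. Since $x_{i+1}$ is another point of $\ell_i$, we have $g_{i+1}=g_is_i^{n_i}c_i$ with $n_i\neq0$ and $c_i\in C$. Hence
\begin{equation}\label{cycle}
s_1^{n_1}c_1\cdots s_r^{n_r}c_r=1 .
\end{equation}
By exponent sums, no letter occurs exactly once among $s_1,\dots,s_r$. As $r\leq3$, they are all equal to one letter $s$. Since $\ell_i\neq\ell_{i+1}$, no $c_i$ lies in $C_s$.

The relation \eqref{cycle} holds in the even Artin group $A':=A_{v^\perp\cup\{s\}}$, which has fewer generators than $A$. Killing $s$ gives $c_1\cdots c_r=1$. Put $p_i:=c_1\cdots c_{i-1}$. Then \eqref{cycle} becomes
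$$(p_1sp_1^{-1})^{n_1}\cdots(p_rsp_r^{-1})^{n_r}=1 .$$
The set of points of $I(A',s)$ is $C/C_s$. Cyclically consecutive cosets among $p_1C_s,\dots,p_rC_s$ are distinct, so all of them are distinct. We have found a short relation in the limit of the line system of $(A',s)$. This system is admissible, by the induction hypothesis and Lemma~\ref{local}. This contradicts Proposition~\ref{cat}(iii).
\end{proof}

\begin{rema}
When $A'$ has two generators, the impossibility of \eqref{cycle} is a case of the syllable length estimate of Appel and Schupp \cite{AS}. The proposition is also close in spirit to Charney's theorem \cite{Cha} that the Deligne complex of a locally reducible Artin group is CAT(0). We do not use these results.
\end{rema}

\begin{proof}[Proof of Theorem~\ref{square}]
Since $A=K\rtimes B$, the group $\ncl{v^2}$ is the normal closure in $K$ of the elements $v_g^2$. So it is the kernel of $K\to\bar K$. The group of the line $g\langle s\rangle C_s$ lies in $gA_{\{v,s\}}g^{-1}$, and each $\langle v_g\rangle$ is conjugate to $\langle v\rangle$. As $N$ is normal in $A$, it meets all conjugates of these groups trivially. By Proposition~\ref{girth}, we can apply Proposition~\ref{morse} to $H:=N\cap\ncl{v^2}$.
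\end{proof}

\section{The double and its monomial representations}\label{sec:double}

In this section $A$ is an even Artin group on a complete graph. So $S=\{v\}\sqcup v^\perp\sqcup L$.

\subsection{The double}
Take a copy $L'=\{s'\mid s\in L\}$ of $L$, and put $s':=s$ for $s\in v^\perp$. Let $D$ be the Artin group with vertex set $v^\perp\sqcup L\sqcup L'$ and the following edges:
\begin{itemize}
\item $\{s,t\}$ and $\{s',t'\}$, labelled $m_{st}$, for distinct $s,t\in S\setminus\{v\}$;
\item $\{s,s'\}$, labelled $k_s$, for $s\in L$.
\end{itemize}
For distinct $a,b\in L$, there is no edge between $a$ and $b'$. The exchange $s\leftrightarrow s'$ defines an action of a group $\langle\iota\rangle$ of order $2$ on $D$.

\begin{lemm}\label{double}
There is a surjective homomorphism $\kappa\colon A\to D\rtimes\langle\iota\rangle$ with $\kappa(v)=\iota$ and $\kappa(s)=s$ for $s\neq v$. Its kernel is $\ncl{v^2}$.
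\end{lemm}

\begin{proof}
In $A/\ncl{v^2}$, put $s':=vsv$. Then
$$(sv)^{k}=\underbrace{ss's\cdots}_{k}\,v^k\quad\text{and}\quad(vs)^k=\underbrace{s'ss'\cdots}_{k}\,v^k .$$
So the relation between $v$ and $s$ is equivalent to $s=s'$ if $s\in v^\perp$, and to the Artin relation of length $k_s$ between $s$ and $s'$ if $s\in L$. The relations between the $s'$ are conjugates of the relations between the $s$. This turns the presentation of $A/\ncl{v^2}$ into that of $D\rtimes\langle\iota\rangle$.
\end{proof}

This construction is classical for the Artin groups of types $B_n$ and $D_n$ (see \cite{All}), and for Coxeter groups (see \cite{Gal}).

\subsection{A substitute for a retraction}
Fix $b\in L$. We look for a homomorphism from $D$ which is injective on $D_{-b'}$. If $k_b$ is even, killing $b'$ is one. If $k_b$ is odd, then $b$ and $b'$ are conjugate, and we need another construction.

Let $G_b$ be the subgroup of $D$ generated by all vertices except $b$ and $b'$. Killing both $b$ and $b'$ gives a retraction $r_b\colon D\to G_b$. Put $E:=A_{S\setminus\{v,b\}}$. This is a subgroup of $B$ and of $G_b$, and the presentations show that
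$$D_{-b'}=G_b*_EB .$$
Let $\phi\colon G_b\to E$ be the retraction with $\phi(s)=\phi(s')=s$. We have two embeddings
$$\delta\colon G_b\to B\times G_b,\quad g\mapsto(\phi(g),g),\qquad\qquad \varepsilon\colon B\to B\times G_b,\quad x\mapsto(x,\rho_b(x)),$$
which agree on $E$. Put $\beta:=\varepsilon(b)=(b,1)$, and form the HNN extension
$$\Pi_b:=\langle\, B\times G_b,\ \tau\mid \tau\,\delta(e)\,\tau^{-1}=\delta(e)\ \ (e\in E)\,\rangle .$$
Let $\eta_b\colon\Pi_b\to B\times G_b$ be the retraction which kills $\tau$. Its kernel meets the vertex group trivially, so it is free.

\begin{lemm}\label{britton}
The homomorphism $\psi\colon G_b*_EB\to\Pi_b$ given by $\psi(g)=\delta(g)$ on $G_b$ and by $\psi(x)=\tau\varepsilon(x)\tau^{-1}$ on $B$ is injective.
\end{lemm}

\begin{proof}
It is injective on $G_b$. Any other element can be written $g_0x_1g_1\cdots x_ng_n$ with $n\geq1$, $x_i\in B\setminus E$, $g_i\in G_b$, and $g_i\notin E$ for $0<i<n$. Its image is
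$$\delta(g_0)\,\tau\,\varepsilon(x_1)\,\tau^{-1}\delta(g_1)\,\tau\cdots\tau\,\varepsilon(x_n)\,\tau^{-1}\delta(g_n).$$
No term between two consecutive stable letters lies in $\delta(E)$. By Britton's lemma the image is not trivial.
\end{proof}

We regard the wreath product $\Pi_b\wr\mathfrak{S}_n$ as the group of $n\times n$ monomial matrices with nonzero entries in $\Pi_b$. Put $d_b:=1$ if $k_b$ is even, and $d_b:=k_b$ if $k_b$ is odd.

\begin{prop}\label{monomial}
There is a homomorphism $\theta_b\colon D\to\Pi_b\wr\mathfrak{S}_{d_b}$ with the following properties.
\begin{enumerate}
\item[(i)] It is injective on $D_{-b'}$.
\item[(ii)] The induced map $\sigma_b\colon D\to\mathfrak{S}_{d_b}$ kills all vertices other than $b$ and $b'$.
\item[(iii)] For $x\in D$, the image under $\eta_b$ of each nonzero entry of $\theta_b(x)$ has second coordinate $r_b(x)$.
\end{enumerate}
\end{prop}

\begin{proof}
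If $k_b$ is even, let $\theta_b$ be the retraction which kills $b'$, followed by $\psi$.

Assume that $k:=k_b$ is odd, so that $k\geq3$. Put
$$J:=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad J_\tau:=\begin{pmatrix}0&\tau\\ \tau^{-1}&0\end{pmatrix}.$$
For $g\in G_b$, let $\theta_b(g)$ be the scalar matrix $\delta(g)$ of size $k$. Define the block diagonal matrices
$$\theta_b(b):=\diag(\tau\beta\tau^{-1},J_\tau,J,\dots,J),\qquad \theta_b(b'):=\diag(J,\dots,J,\beta).$$
We check the defining relations which involve $b$ or $b'$. Let $s\in S\setminus\{v,b\}$, and recall that $m_{bs}$ is even.

\emph{The relation between $b$ and $s$} can be checked block by block. In the first block it is the relation between $\psi(b)$ and $\psi(s)$. The other blocks commute with $\delta(s)$, because $\tau$ does.

\emph{The relation between $b'$ and $s'$} holds in the blocks $J$, which commute with scalars. In the last block it concerns $\beta=(b,1)$ and $\delta(s')=(s,s')$, and it holds in both coordinates.

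\emph{The relation between $b$ and $b'$.} Put $U:=\diag(\tau,\tau,1,\dots,1)$. Then
$$P:=U^{-1}\theta_b(b)U=\diag(\beta,J,\dots,J),\qquad Q:=U^{-1}\theta_b(b')U=\diag(J,\dots,J,\beta).$$
Consider the path with vertices $1,\dots,k$ and edges of weight $1$, with a loop of weight $\beta$ at each end. Row $i$ of an alternating product of $k$ factors $P,Q$ records a walk of $k$ steps from $i$. For one of the two products, the walk takes $i-1$ steps to the vertex $1$, runs through the loop, and takes $k-i$ steps back. For the other, it takes $k-i$ steps to the vertex $k$, runs through the loop, and takes $i-1$ steps back. Both walks end at $k+1-i$ and have weight $\beta$. So the two products are equal.

Thus $\theta_b$ is a homomorphism. For either parity of $k_b$, and for $x\in D_{-b'}$, the $(1,1)$ entry of $\theta_b(x)$ is $\psi(x)$. So (i) follows from Lemma~\ref{britton}. Property (ii) is clear. Property (iii) holds for the generators of $D$, and is preserved by products and inverses.
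\end{proof}

\begin{rema}
For odd $k$, the matrices $P$ and $Q$ remember the crossings of one mirror of a dihedral group and forget the others. The retractions of pure Artin groups of Godelle and Paris \cite{GP} rest on the same idea.
\end{rema}

\section{Proof of Theorem~\ref{main} and applications}\label{sec:main}

\subsection{The inductive step}
We do not know that $D$ or $G_b$ is poly-free. This is not needed, because $N$ will have trivial image in $G_a$ and $G_b$.

\begin{proof}[Proof of Proposition~\ref{step}]
We have $a,b\in L$, so Section~\ref{sec:double} applies to both vertices. Put $\theta_a':=\theta_a\circ\iota$. It is injective on $\iota(D_{-a'})=D_{-a}$. The vertices $a$ and $b'$ are not joined by an edge. By \eqref{split}, the group $D$ is an amalgamated product of $D_{-a}$ and $D_{-b'}$. The normal subgroup
$$\Phi:=\ker\theta'_a\cap\ker\theta_b$$
of $D$ meets both factors trivially. So $\Phi$ is free.

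Let $A^\circ$ be the set of $x\in A$ such that $\kappa(x)\in D$ and the matrices $\theta_a'(\kappa(x))$ and $\theta_b(\kappa(x))$ are diagonal. This is a subgroup of finite index. The diagonal entries define $d:=d_a+d_b$ homomorphisms $\lambda_1,\dots,\lambda_d$ from $A^\circ$ to $\Pi_a$ or $\Pi_b$. Let $\mu_i\colon A^\circ\to B$ be the first coordinate of $\eta_a\circ\lambda_i$ or $\eta_b\circ\lambda_i$, according to the case. Put $\mu:=(\mu_1,\dots,\mu_d)$.

For $s\in\{a,b\}$, let $R_s$ be the normal closure of $\{s,s'\}$ in $D$. It is stable under $\iota$. Since $\ker\rho_s$ is the normal closure of $s$ in $A$, we have $\kappa(N)\subset R_a\cap R_b$. By Proposition~\ref{monomial}(ii), $\sigma_b$ kills $R_a$ and $\sigma_a$ kills $R_b$. Hence $N\subset A^\circ$.

Moreover $r_a$ kills $R_a$ and $r_b$ kills $R_b$. Put $N_0:=N\cap\ker\mu$. By Proposition~\ref{monomial}(iii), each $\lambda_i$ maps $N_0$ into one of the free groups $\ker\eta_a$ and $\ker\eta_b$. Define
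$$N_i:=N_{i-1}\cap\ker\lambda_i\quad(1\leq i\leq d),\qquad N_{d+1}:=N\cap\ker\kappa,\qquad N_{d+2}:=1 .$$
These groups are normal in $A^\circ$. They form a chain, since $\mu$ and the $\lambda_i$ factor through $\kappa$.

For $1\leq i\leq d$, the quotient $N_{i-1}/N_i$ embeds in $\ker\eta_a$ or $\ker\eta_b$, so it is free. The quotient $N_d/N_{d+1}$ embeds in $\Phi$, so it is free. Finally, each $A_{\{v,s\}}$ lies in $A_{-a}$ or in $A_{-b}$, and therefore meets $N$ trivially. By Lemma~\ref{double} and Theorem~\ref{square}, the group $N_{d+1}=N\cap\ncl{v^2}$ is free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We use induction on $|S|$, the case $|S|\leq1$ being clear. There are three cases.

(i) \emph{Two distinct vertices $a,b$ are not joined by an edge.} This is the reduction of \cite{Wu}. By \eqref{split}, the group $N:=\ker\rho_a\cap\ker\rho_b$ is free. The quotient $A/N$ embeds in $A_{-a}\times A_{-b}$. Both assertions follow from the induction hypothesis.

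(ii) \emph{The graph is complete, and each vertex lies on at most one edge with label at least~$4$.} Then $A$ is a direct product of copies of $\Z$ and of Artin groups on one edge with label $2k\geq 4$. By \eqref{presK}, such a group is $F_k\rtimes\Z$. So $A$ is normally poly-free.

(iii) \emph{The graph is complete, and there are distinct vertices $v,a,b$ with $m_{va},m_{vb}\geq4$.} We apply Proposition~\ref{step}. The quotient $A/N$ embeds in $A_{-a}\times A_{-b}$, the quotient $N/N_0$ embeds in $(A_{-v})^d$, and $N_0$ is poly-free. By the induction hypothesis, $A$ is poly-free.

Furthermore, $A^\circ/N_0$ embeds in $A_{-a}\times A_{-b}\times(A_{-v})^d$. So it has a normally poly-free subgroup $A^{\circ\circ}/N_0$ of finite index. Pull back a normal series of this subgroup with free quotients, and continue it by $N_0\supset\dots\supset N_{d+2}$. This shows that $A^{\circ\circ}$ is normally poly-free.
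\end{proof}

\subsection{Group rings}

\begin{proof}[Proof of Corollary~\ref{cor}]
(i) Free groups are locally indicable, and this property is closed under extensions. So $A$ is locally indicable. Such groups are left-orderable \cite{BuH}, and their group algebras over fields have no zero divisors and only trivial units \cite{Hig}.

(ii) Locally indicable groups satisfy the strong Atiyah conjecture over $\mathbb{C}$, by Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JL}.

(iii) Countable free groups satisfy the Baum--Connes conjecture with coefficients \cite{HK}. By Oyono-Oyono \cite{Oyo}, an extension satisfies it if the kernel and the quotient do and the quotient is torsion-free. We conclude by induction along a series of $A$ with free quotients.

(iv) Normally poly-free groups satisfy the Farrell--Jones conjectures with coefficients and finite wreath products. This is due to Br\"uck, Kielak and Wu \cite{BKW}, and rests on \cite{BFW}; see also \cite{Wu}. This version of the conjectures passes from a subgroup of finite index to the whole group. So it holds for $A$.
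\end{proof}

\end{document}
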